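\documentclass{amsart}
\usepackage{amssymb}

\renewcommand\P{\mathbb P}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\ft{\mathfrak t}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\cU{\mathcal U}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand{\E}{\mathrm{e}}
\DeclareMathOperator\res{res}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\DR{DR}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
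\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[proposition]{Remarks}

\begin{document}

\title[Fuchsian equations with general exponents]{Variations of Hodge structures and geometric origin for Fuchsian equations with general exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider local systems of rank $n\ge2$ on $\P^1-S$, where $S$ is an arbitrary set of $k$ points. For $n=2$, $k=3$ the irreducible ones are hypergeometric, and they are of geometric origin whenever their exponents are rational. We prove that the opposite happens if $k\ge4$, or if $k=3$ and $n$ is large: the exponents of a local system of geometric origin must satisfy one of finitely many linear congruences. Thus, for almost all rational exponents, no choice of accessory parameters gives a Picard--Fuchs equation, and the relative character variety has no point of geometric origin. The proof rests on a study of the Hodge numbers of Galois conjugates by means of parabolic Higgs bundles.
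\end{abstract}

\maketitle

\section{Introduction}
Fix a set $S\subset\P^1_\C$ of $k\ge3$ points, an integer $n\ge2$, and rational numbers
\begin{equation}\label{eq:alpha}
 \alpha_{s,i}\quad(s\in S,\ 1\le i\le n),\qquad\sum_{s,i}\alpha_{s,i}=0.
\end{equation}
We are interested in rank $n$ local systems on $X:=\P^1_\C-S$ with \emph{exponents}~\eqref{eq:alpha}. This means that the local monodromy at $s$ has eigenvalues $\exp(2\pi\sqrt{-1}\alpha_{s,i})$. A local system is \emph{of geometric origin\/} if, over a dense open subset of $X$, it is a direct summand of the cohomology of a smooth projective family.

By a theorem of Katz~\cite{Katz}, every irreducible \emph{rigid\/} local system with rational exponents is of geometric origin. The basic examples are the hypergeometric ones. Their Hodge numbers are explicit functions of the exponents, as was conjectured by Corti and Golyshev~\cite{CG} and proved by Fedorov~\cite{Fedorov} with the help of~\cite{DS}.

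If the numbers~\eqref{eq:alpha} are general, then only the Gauss case $n=2$, $k=3$ is rigid. In the other cases the local systems with these exponents form a variety of dimension $kn(n-1)-2n^2+2>0$; classically, the differential equation has accessory parameters. This variety contains complex variations of Hodge structures by~\cite{Simpson}, and one would like to know whether it contains a point of geometric origin. We show that this almost never happens.

\begin{theorem*}
Assume that $k\ge4$, or that $k=3$ and $n\ge n_0$, where $n_0$ is an absolute constant. There is a number $N_0=N_0(S,n)$ with the following property. If some local system on $X$ with exponents~\eqref{eq:alpha} is of geometric origin, then
\[
 \sum_{s,i}c_{s,i}\alpha_{s,i}\in\Z
\]
for some integers $c_{s,i}$, not all equal, with $|c_{s,i}|\le N_0$.
\end{theorem*}

This follows from Theorem~\ref{th:main} below. The first case, $n=2$ and $k=4$, includes the Heun equation. We do not settle the finitely many cases $k=3$, $3\le n<n_0$.

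Conjectures of Esnault--Kerz~\cite{EK} and Budur--Wang~\cite{BW} predicted that local systems of geometric origin are Zariski dense in character varieties. Landesman and Litt~\cite{LL} disproved this. They showed that on a very general curve of genus $g$ such a local system has finite monodromy if its rank is less than $2\sqrt{g+1}$. Their argument moves the curve, and their bound is empty in genus zero. For $n=2$, $k=4$ and particular local monodromy there are finiteness and classification results of Lam~\cite{Lam} and Lam--Litt~\cite{LamLitt}. In our theorem the curve is fixed and may be defined over $\Q$, the rank is not bounded above, and the conclusion is that there are no geometric points at all.

Instead of moving the curve, we move the exponents by Galois conjugation. The Hodge filtration of a conjugate maximizes a sum of parabolic degrees. Integrality forces this maximum to be, in the limit, a periodic piecewise linear function of the exponents alone. We use the periodicity to see how the Hodge numbers change across a wall, and conclude that almost all conjugates have minimal energy in the sense of Wu~\cite{Wu}; see Theorem~\ref{th:minimal}. The equidistribution of points of small height then leads to a contradiction.

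\section{Main results}\label{sect:main}
We number the points of $S$ by $1,\ldots,k$ and choose standard generators $\gamma_1,\ldots,\gamma_k$ of $\pi_1(X)$. Put $\E(x):=\exp(2\pi\sqrt{-1}x)$, and write $\{x\}$ for the fractional part of $x\in\R$. Let $\ft\subset\C^{kn}$ be the space of vectors $(\alpha_{s,i})$ with sum zero, let $\ft_\R$ be its real part, and let $\Lambda:=\ft\cap\Z^{kn}$. The map $\E$ identifies $\ft/\Lambda$ with the torus of eigenvalues
\[
 T:=\Bigl\{(\xi_{s,i})\in(\C^\times)^{kn}:\prod\xi_{s,i}=1\Bigr\}.
\]
Let $M$ be the affine variety over $\Q$ classifying pairs $(\rho,\xi)$, where $\rho:\pi_1(X)\to\GL_n$ is a semisimple representation up to conjugation, and $\xi\in T$ lists the eigenvalues of the $\rho(\gamma_s)$. A sequence of points of an irreducible variety over $\bar\Q$ is \emph{generic\/} if every proper closed subvariety contains only finitely many of its terms.

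\subsection{Local systems with general exponents}
As in~\cite{Fedorov}, CPVHS stands for a complex polarizable variation of Hodge structures.

\begin{definition}
A semisimple local system is \emph{of integral Hodge type\/} if its traces are algebraic integers and each of its Galois conjugates underlies a CPVHS.
\end{definition}

Local systems of geometric origin are of integral Hodge type, see e.g.~\cite{LL}. Let $\Xi\subset T$ be the set of eigenvalues of rank $n$ local systems of integral Hodge type on~$X$. By the monodromy theorem, $\Xi$ consists of torsion points.

\begin{theorem}\label{th:main}
There is an absolute constant $n_0$ such that the following holds. If $k\ge4$ and $n\ge2$, or if $k=3$ and $n\ge n_0$, then $\Xi$ is contained in a finite union of proper algebraic subgroups of $T$.
\end{theorem}

The proof is completed in Section~\ref{sect:proofmain}. A proper subgroup lies in the kernel of a non-trivial character, so we get the theorem of the introduction.

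\begin{corollary}
Let $n$ and $k$ be as in Theorem~\ref{th:main}. Among the $N$-torsion points of $T$, the proportion of those that come from a local system of geometric origin is $O(1/N)$. Local systems of geometric origin are not Zariski dense in $M$.
\end{corollary}
\begin{proof}
A proper algebraic subgroup has $O(N^{\dim T-1})$ points killed by $N$, and $M$ dominates $T$.
\end{proof}

\begin{corollary}
Fix $t\in\C-\{0,1\}$ and consider the Heun equation
\[
 y''+\Bigl(\frac{c}z+\frac{d}{z-1}+\frac{a+b+1-c-d}{z-t}\Bigr)y'+\frac{abz-q}{z(z-1)(z-t)}\,y=0.
\]
If $(a,b,c,d)\in(\C/\Z)^4$ lies outside a finite union of proper algebraic subgroups, then its monodromy is not of geometric origin for any $q\in\C$.
\end{corollary}
\begin{proof}
The eigenvalues of Heun equations form a $4$-dimensional subtorus of $T$. Together with the eigenvalues of scalar local systems it generates $T$. Since $\Xi$ is stable under twisting by characters of finite order, $\Xi$ cannot be dense in this subtorus. Now apply the theorem.
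\end{proof}

\begin{remarks}
(a) The subgroups may depend on $S$, and the proof does not determine them. The constant $n_0$ is effective.

(b) We let all $kn$ exponents vary. For local monodromy with repeated eigenvalues non-rigidity alone is not enough. For instance, the tensor product of two Gauss systems with disjoint singularities is not rigid, although it has one free exponent difference at each of its six singular points.
\end{remarks}

\subsection{Hodge numbers of Galois conjugates}
Let $W$ be a CPVHS on $X$ and let $\jmath:X\to\P^1$ be the embedding. Denote by $h^q(W)$ the Hodge numbers of $H^1(\P^1,\jmath_*W)$; see Section~\ref{sect:cohomology}. We call an irreducible CPVHS $V$ \emph{minimal\/} if $h^q(\End V)=0$ for $q\ne0,1$. Rigid local systems and unitary local systems are examples. This condition is the subject of~\cite{Wu}, which generalizes~\cite{DT}.

A vector $w\in\ft$ is \emph{regular at $s$} if $w_{s,i}-w_{s,j}\notin\Z$ for $i\ne j$, and \emph{regular\/} if this holds for all $s$. A \emph{selection\/} $I$ is a collection of subsets $I_s\subset\{1,\ldots,n\}$, $s\in S$, of the same cardinality $b$. It is \emph{proper\/} if $0<b<n$. We write $\one_I\in\Z^{kn}$ for its indicator vector and put $w(I):=\langle\one_I,w\rangle$. For regular $w\in\ft_\R$ set
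\[
 g_I(w):=\sum_s\ \sum_{i\in I_s,\,j\notin I_s}\Bigl(\{w_{s,j}-w_{s,i}\}-\frac1k\Bigr).
\]
Let $\cU$ be the set of regular $w\in\ft_\R$ such that $g_I(w)>0$ for all proper $I$. It is open and $\Lambda$-periodic.

\begin{theorem}\label{th:minimal}
Let $n\ge2$ and $k\ge3$. Let $x_m\in M(\bar\Q)$ be points of integral Hodge type whose images in $T$ form a generic sequence. After passing to a subsequence, the Galois orbits of the $x_m$ equidistribute to a measure on $M(\C)$ for which almost every point

{\rm(a)} underlies an irreducible minimal CPVHS;

{\rm(b)} is unitary, if its exponents belong to $\cU$.
\end{theorem}

We prove this in Section~\ref{sect:proofminimal}. Theorem~\ref{th:main} will be obtained by showing that, for the stated $n$ and $k$, no such sequence exists.

\section{Parabolic degrees and energy}

\subsection{Filtered bundles}\label{sect:filtered}
Let $\rho$ be a representation, not necessarily semisimple, with regular exponents $\alpha\in\ft$. Let $(V,\nabla)$ be the corresponding algebraic bundle on $X$ with regular singular connection. Near $s\in S$ it has a meromorphic basis $e_{s,i}$ with $\nabla e_{s,i}=\alpha_{s,i}e_{s,i}\,dz/z$, where $z$ is a local coordinate. (We orient the loops accordingly.) Given $w\in\ft_\R$, define a valuation at $s$ by
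\[
 v_s\Bigl(\sum_if_ie_{s,i}\Bigr):=\min_i(\ord_sf_i+w_{s,i}).
\]
For $x\in X$ let $v_x$ be the order of vanishing. This makes $V$ a filtered, or parabolic, bundle as in~\cite{Simpson}. We stress that $w$ need not be equal to $\alpha$.

The valuations pass to subbundles, quotients, duals and tensor products. If $U$ is any of these and $u$ is a non-zero rational section of $\det U$, then
\[
 \deg U=\deg_wU:=\sum_{x\in\P^1}v_x(u).
\]
We have $\deg V=0$. The \emph{weights\/} of $U$ at $s$ are the values of $v_s$, modulo $\Z$, on an orthogonal basis. Let $U_{\ge0}$ and $U_{>0}$ be the extensions of $U$ to $\P^1$ defined by $v_s\ge0$ and $v_s>0$. The Serre dual of $U_{\ge0}$ is $U^\vee_{>0}\otimes\Omega^1(S)$, and
\begin{equation}\label{eq:RR}
 \chi(U_{\ge0})=\deg U+\rk U-\sum_u\{u\},
\end{equation}
where $u$ runs over the weights at all points of $S$. For subbundles $U,U'\subset V$ we have
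\begin{equation}\label{eq:super}
 \deg U\le\deg(U\cap U')+\deg\bigl((U+U')/U'\bigr).
\end{equation}
Equality holds if and only if $U\to(U+U')/U'$ is \emph{strict}, that is, at every point of $\P^1$ every local section has a lift with the same valuation.

For $U\subset V$ the term $v_s(u)$ equals $\min_J(\ord_su_J+\sum_{i\in J}w_{s,i})$, where $u_J$ are the Pl\"ucker coordinates. Thus $\deg_wU$ is a concave piecewise linear function of $w$. An \emph{alcove\/} is a connected component of the set of regular $w\in\ft_\R$. On an alcove the weights of $V$ at $s$ are distinct, so the minimum is attained at a unique $J$, which indexes the weights of $U$. These sets form a selection $I(U)$. On the alcove $\deg_wU$ is affine with gradient $\one_{I(U)}$, and $U\subset U'$ implies $I(U)\subset I(U')$.

A finite decreasing filtration $G^\bullet$ of $V$ is \emph{transversal\/} if $\nabla G^q\subset G^{q-1}\otimes\Omega^1$. Its \emph{energy\/} is $\sum_q\deg_wG^q$. On an alcove, its \emph{type\/} is the vector $p\in\Z^{kn}$ with $p_{s,i}:=\max\{q:i\in I(G^q)_s\}$. The type is the gradient of the energy; note that gradients on $\ft_\R$ are defined modulo constant vectors. Put
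\[
 \cE(\rho,\alpha;w):=\max\Bigl\{\sum_q\deg_wG^q:G^\bullet\text{ is transversal},\ G^0=V,\ G^n=0\Bigr\}.
\]
On a bounded set of $w$ the functions $\deg_wU$ are bounded above, and only finitely many distinct ones exceed a given constant. Hence $\cE(\rho,\alpha;\cdot)$ is locally a maximum of finitely many energies. It is continuous, non-negative, piecewise linear, and convex on each alcove. Every two-step filtration is transversal, so it vanishes exactly when $V$ is semistable.

\subsection{Variations of Hodge structures}
The exponents of a CPVHS are real, and unless we say otherwise we filter it by $w=\alpha$. Let $F^\bullet$ be its Hodge filtration, $\theta:=\gr_F\nabla$ its Higgs field, and $\eps(V):=\sum_q\deg F^q$. A CPVHS is a sum of irreducible ones, and on an irreducible local system it is unique up to a shift~\cite[Prop.~1.13]{Deligne}. After shifts we may assume that $F^0=V$ and $F^n=0$. We collect the analytic facts that we need.

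\begin{proposition}\label{pr:VHS}
{\rm(a)} Parallel transport along a path of hyperbolic length $\ell$ has norm at most $\exp(Cn^{3/2}\ell)$ in the Hodge metric, where $C$ is an absolute constant.

{\rm(b)} If $V$ is irreducible, then $(\gr_FV,\theta)$ is a stable filtered Higgs bundle of degree zero. It is trivial only if $V$ is trivial.

{\rm(c)} We have $\eps(V)\ge0$. If $\eps(V)=0$, then $V$ is unitary.

{\rm(d)} Every sequence of CPVHS of rank $n$ has a subsequence that converges, together with its monodromy in suitable bases, to a CPVHS. The numbers $\deg F^q$ converge as well. The same holds if the complex structure of $X$ varies in a compact subset of the Teichm\"uller space.
\end{proposition}
\begin{proof}
The norm of $\theta$ with respect to the Hodge and hyperbolic metrics is at most an absolute multiple of $\binom{n+1}3^{1/2}$. This is the basic estimate of~\cite[\S2]{Simpson} and~\cite{SS}, and it gives~(a). Part~(b) is contained in the correspondence of~\cite{Simpson}; see also~\cite[\S4]{LL}. By the Chern--Weil formula~\cite[\S6]{Simpson}, $\deg F^q$ is a positive constant times the integral of $|\theta|_{\gr^q}|^2$, whence~(c).

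For~(d), normalize the period maps at a base point. They are equicontinuous by the basic estimate, and the monodromy is bounded by~(a), as in~\cite{Deligne}. So a subsequence converges. Since $X$ has finite area, the degrees converge by dominated convergence.
\end{proof}

The next lemma is a variational form of Simpson's description of the Hodge filtration in~\cite{SimpsonIterated}.

\begin{lemma}\label{lm:max}
Let $V$ be an irreducible CPVHS. Every transversal filtration has energy at most $\eps(V)$, with equality only for the shifts of $F^\bullet$.
\end{lemma}
\begin{proof}
Let $G^{q,r}$ be the image of $G^q\cap F^r$ in $\gr_F^r$. The subbundles $H_m:=\bigoplus_rG^{r+m,r}$ are preserved by $\theta$. By~\eqref{eq:super},
\[
 \sum_q\deg G^q\le\sum_q\Bigl(\sum_r\deg G^{q,r}\Bigr)=\sum_rr\deg\gr_F^r+\sum_m\deg H_m.
\]
The first sum on the right is $\eps(V)$. By stability $\deg H_m\le0$, with equality only if $H_m$ is zero or everything. If this happens for all $m$, then $G^\bullet$ is a shift of $F^\bullet$.
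\end{proof}

\subsection{Hodge numbers of cohomology}\label{sect:cohomology}
Let $W$ be a CPVHS with semisimple local monodromy and without trivial summands. The complex
\[
 \DR(W):=\bigl[W_{\ge0}\to W_{>0}\otimes\Omega^1(S)\bigr]
\]
computes the cohomology of $\jmath_*W$. It is filtered by the subcomplexes $F^q\DR(W)$ formed from $F^qW$ and $F^{q-1}W$. The graded complex has no $\mathbb H^0$ by Proposition~\ref{pr:VHS}(b), and no $\mathbb H^2$ by duality. Hence all subquotients of this filtration have cohomology only in degree one. In particular, $\mathbb H^1(F^q\DR(W))$ embeds into $H^1(\P^1,\jmath_*W)$, and
\[
 h^q(W)=\chi\bigl(\gr^{q-1}_{>0}\otimes\Omega^1(S)\bigr)-\chi\bigl(\gr^q_{\ge0}\bigr),\qquad h^q(W^\vee)=h^{1-q}(W).
\]
Put $\Delta(W):=\sum_qq(q-1)h^q(W)$. This is a non-negative integer. Substituting~\eqref{eq:RR}, we obtain
\begin{equation}\label{eq:Delta}
 \Delta(W)=2\eps(W)+\sum_q\sum_uc(q,u),
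\end{equation}
where $u$ runs over the weights of $\gr^qW$ at all points of $S$, and
\[
 c(q,u):=q(q-1)\{u\}+q(q+1)\{-u\}-2q^2/k=c(-q,-u).
\]
For selections $A$, $B$ and $p\in\Z^{kn}$ set
\[
 C_p^{A,B}(w):=\sum_s\ \sum_{i\in A_s,\,j\in B_s}c(p_{s,j}-p_{s,i},\,w_{s,j}-w_{s,i}).
\]
We write $C_p(w)$ when both $A$ and $B$ consist of all indices. Now let $V$ be an irreducible CPVHS with regular exponents $w$, whose Hodge filtration has type $p$. Since $\eps(\End V)=2n\eps(V)$, for the traceless endomorphisms we get
\begin{equation}\label{eq:DeltaEnd}
 \Delta(\End^0V)=4n\eps(V)+C_p(w).
\end{equation}
This number vanishes if and only if $V$ is minimal.

\section{The limit distribution of Galois conjugates}\label{sect:limit}
Let $x_m$ be as in Theorem~\ref{th:minimal}. Passing to a subsequence, we may assume that $x_m$ is generic in an irreducible subvariety of $M_{\bar\Q}$. This subvariety dominates $T$. Therefore the fundamental group of its smooth locus maps onto a subgroup $\Lambda'\subset\Lambda$ of finite index. The smooth locus lifts to $M\times_TT'$, where $T':=\ft/\Lambda'$. Let $Z$ be the closure of a lift. From now on we regard $x_m$ as points of $Z$.

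Let $K\subset\C$ be a number field over which $Z$ is defined. The points of $(M\times_TT')(\C)$ underlying a CPVHS form a compact set $\cK$ by Proposition~\ref{pr:VHS}(d). So we may assume that, for each embedding $\tau:K\to\C$, the conjugates of $x_m$ above $\tau$ equidistribute to a probability measure $\nu^\tau$ on $Z^\tau(\C)\cap\cK$. The measure of Theorem~\ref{th:minimal} is the image of the average of the $\nu^\tau$. We write $\nu$ for the measure on $Z$. Everything proved about $(Z,\nu)$ applies to each $(Z^\tau,\nu^\tau)$, because the existence of a lift along an isogeny of tori is preserved by conjugation.

A non-trivial character of $T'$ sends $x_m$ to roots of unity of order tending to infinity. It follows that $\nu$ projects to the Haar measure on $\ft_\R/\Lambda'$. In particular, there is a point of $\supp\nu$ above every $w\in\ft_\R$.

\subsection{Analytic subsets have measure zero}
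Let $f$ be a polynomial with integer coefficients in the traces and in the characters of $T'$, not identically zero on $Z$. Then $f(x_m)$ is a non-zero algebraic integer for large $m$. Taking norms and using the upper semicontinuity of $\log|f|$, we get
\begin{equation}\label{eq:norm}
 \sum_\tau\int\log|f|\,d\nu^\tau\ge0.
\end{equation}
In particular, $\nu$ is carried by the open set $Z^\circ$ of smooth points of $Z$ that are irreducible and have regular exponents. The following is an argument in the style of Fekete.

\begin{lemma}\label{lm:polar}
A nowhere dense analytic subset of an open subset of $Z^\circ(\C)$ has $\nu$-measure zero.
\end{lemma}
\begin{proof}
Let $d:=\dim Z$. Such a subset is covered by countably many sets $Y=\varphi(\bar D)$, where $\bar D\subset\C^{d-1}$ is the closed unit polydisc and $\varphi$ is holomorphic near $3\bar D$. Among the traces and the characters of $T'$ choose $d$ functions that are algebraically independent on $Z$.

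Consider the polynomials in these functions of degree less than $N$ in each variable, with integer coefficients in $[0,e^N]$. There are at least $\exp(N^{d+1})$ of them, and they are bounded by $e^{O(N)}$ on $\cK\cup\varphi(3\bar D)$. Put $J:=\lfloor N^{1+1/(2d)}\rfloor$. Up to an error $e^{-J}$, there are only $\exp(O(J^d))$ possibilities for the Taylor coefficients of order less than $J$ of their pullbacks by $\varphi$. Since $J^d=o(N^{d+1})$, two of the polynomials have the same coefficients up to this error.

By the Cauchy estimates their difference $f$ satisfies $|f|\le e^{-J/2}$ on $Y$ for large $N$. Now~\eqref{eq:norm} gives $J\nu(Y)\le O(N)$, so $\nu(Y)=0$.
\end{proof}

\subsection{The generic energy}
Consider the space of pairs $(\rho,\alpha)$, where $\rho$ is a homomorphism to $\GL_n(\C)$ with regular exponents $\alpha\in\ft$. The pairs lying above $Z^\circ$ form a complex manifold $\tilde Z^\circ$. It is \emph{connected\/} by the choice of $\Lambda'$. Let $\tilde Z$ be its closure in this space. By Proposition~\ref{pr:VHS}(d), $\tilde Z$ contains the semisimple pairs lying above $\supp\nu$.

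\begin{proposition}\label{pr:generic}
There is a function $\cE$ on $\ft_\R$ such that

{\rm(a)} $\cE(\rho,\alpha;w)\ge\cE(w)$ for all $(\rho,\alpha)\in\tilde Z$ and all $w$;

{\rm(b)} $\cE(\rho,\alpha;\cdot)=\cE$ for the pairs lying above $\nu$-almost every point;

{\rm(c)} $\cE$ is $\Lambda'$-periodic;

{\rm(d)} $\eps(V)=\cE(w)$ for every $V\in\supp\nu$ lying above a regular $w$.
\end{proposition}
\begin{proof}
Let $\bar V$ be the extension of $V$ to $\P^1$ generated by the $e_{s,i}$. It depends holomorphically on $(\rho,\alpha)$. Fix integers $r_q$ and $N_q$, and lower bounds for the orders of Pl\"ucker coordinates at the points of $S$. Consider the collections of non-zero maps $\mathcal O(-N_q)\to\bigwedge^{r_q}\bar V$, up to scalars, that satisfy these bounds and generically define a transversal filtration. They form an analytic space proper over the space of pairs. Its image is a closed analytic subset.

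In this way we get countably many analytic subsets. The function $\cE(\rho,\alpha;\cdot)$ is the maximum of the functions of $w$ determined by those discrete data whose subset contains $(\rho,\alpha)$. Each subset either contains $\tilde Z$ or is nowhere dense in $\tilde Z^\circ$. Let $\cE$ be the maximum over the subsets of the first kind. Then~(a) is clear, and~(b) follows from Lemma~\ref{lm:polar}.

For $\lambda\in\Lambda'$ the data $(\rho,\alpha,w)$ and $(\rho,\alpha+\lambda,w+\lambda)$ define the same filtered bundle, and $\tilde Z$ is stable under $\alpha\mapsto\alpha+\lambda$. This gives~(c). Finally, (d) holds almost everywhere by~(b) and Lemma~\ref{lm:max}, and both sides are continuous.
\end{proof}

By~(b), the function $\cE$ has all the properties listed at the end of Section~\ref{sect:filtered}. Each alcove is divided into \emph{chambers\/} on which $\cE$ is affine. For almost every point above a chamber, the type of the Hodge filtration is the gradient of $\cE$ on this chamber.

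\section{Behavior of Hodge data across a wall}\label{sect:wall}
Consider two chambers in the same alcove with a common face of codimension one. Let $p,p'\in\Z^{kn}$ be their gradients. Let $w_0$ be a very general point of the face: an integral linear form takes an integer value at $w_0$ only if it is constant on the face. Choose $V\in\supp\nu$ above $w_0$, and let $\rho$ be its monodromy.

\begin{proposition}\label{pr:wall}
There are complementary proper selections $A$, $B$ and a decomposition $V=V_A\oplus V_B$ into irreducible CPVHS, with exponents indexed by $A$ and $B$, such that, after shifting the two Hodge filtrations,

{\rm(a)} the Hodge filtration of $V$ has type $p$;

{\rm(b)} $p'=p+\one_B$ modulo constant vectors;

{\rm(c)} $h^q(\Hom(V_A,V_B))=0$ for $q\ne0$.
\end{proposition}

We will produce a non-split extension of $V_A$ by $V_B$ in $\tilde Z$. Periodicity of $\cE$ places its class in infinitely many twists of the space $F^0H^1$. If this space were not everything, the class would have to vanish.

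\subsection{Reducibility}
Suppose that $V$ is irreducible. By Lemma~\ref{lm:max} the function $\cE(\rho,w_0;\cdot)$ is affine near $w_0$. By Proposition~\ref{pr:generic} it dominates $\cE$ and agrees with it at $w_0$. This is impossible, since $\cE$ is convex and not differentiable at $w_0$.

So $V$ is reducible. The determinant of a summand gives a proper selection $B$ with $w_0(B)\in\Z$. Let $A$ be its complement. By the choice of $w_0$, the face lies in a hyperplane $w(B)=\mathrm{const}$, and every integral form taking an integer value at $w_0$ is a combination of $\one_A$ and $\one_B$. Thus $V=V_A\oplus V_B$ with irreducible summands. Interchanging $A$ and $B$ if necessary, we may write $p'=p+m\one_B$ with $m\in\Z_{>0}$.

Put $W:=\Hom(V_A,V_B)$. Its local monodromies do not have the eigenvalue $1$, and no eigenvalue occurs at two different points of $S$. Moreover, $W$ is irreducible. Indeed, each $\rho(\gamma_s)$ generates a Zariski dense subgroup of a maximal torus. So the algebraic monodromy group of $V$ is a connected reductive subgroup of maximal rank in $\GL(V_A)\times\GL(V_B)$. It is irreducible on both summands, hence is the whole group.

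\subsection{A non-split extension}
We use the rescaling familiar from Ribet's lemma~\cite{Ribet}. Write $(\rho,w_0)$ as a limit of pairs in $\tilde Z^\circ$. We may assume that $\gamma_1$ acts diagonally in all of them. By irreducibility, the $\Hom(V_A,V_B)$-blocks of the generators are not all zero; they tend to zero. Conjugate by block scalar matrices so that the largest of these blocks has norm one. The opposite blocks still tend to zero. In the limit we get a point $(\tilde\rho,w_0)\in\tilde Z$ corresponding to an extension
\begin{equation}\label{eq:ext}
 0\to V_B\to\tilde V\to V_A\to0.
\end{equation}
It does not split, because an invariant complement would be spanned by eigenvectors of $\tilde\rho(\gamma_1)$.

Choose a coordinate $z$ on $\P^1$ such that $0,\infty\in S$, and $N>0$ such that $N\Lambda\subset\Lambda'$. For $t\in N\Z$ let $\lambda_t\in\Lambda'$ have entries $t$ on $B_0$, entries $-t$ on $B_\infty$, and zero elsewhere.

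\begin{lemma}\label{lm:lift}
Part~{\rm(a)} of Proposition~\ref{pr:wall} holds. With this normalization, for every $t\in N\Z$ there are a transversal filtration $G^\bullet$ of $\tilde V$ and integers $m_A\ge m_B$ such that $G^q\cap V_B=F^{q-m_B}V_B$, and $G^q$ maps onto $F^{q-m_A}V_A$ strictly for the valuations given by $w_0+\lambda_t$.
\end{lemma}
\begin{proof}
Adding $\lambda_t$ does not change the degrees of subbundles of $V_A$ or of $V_B$. By~\eqref{eq:super} and Lemma~\ref{lm:max}, a transversal filtration of $\tilde V$ therefore has energy at most $\eps(V_A)+\eps(V_B)=\cE(w_0)$ at $w_0+\lambda_t$. On the other hand, by Proposition~\ref{pr:generic}, for small $u\in\ft_\R$ we have
\begin{equation}\label{eq:lower}
 \cE(\tilde\rho,w_0;w_0+\lambda_t+u)\ge\cE(w_0+u)\ge\cE(w_0)+\langle p,u\rangle.
\end{equation}
So the bound is attained. Every filtration attaining it is strict and induces shifts of the Hodge filtrations. Its type is $p^0+m_A\one_A+m_B\one_B$, where $p^0$ is the type of the Hodge filtration of $V$. Now~\eqref{eq:lower} says that for each $u$ one of these filtrations satisfies
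\[
 \langle p^0-p,u\rangle+(m_A-m_B)u(A)\ge0.
\]
Taking all $u$ with $u(A)=0$, we see that $p^0-p$ is constant on $A$ and on $B$. Thus we can shift the Hodge filtrations so that $p^0=p$. It remains to take $u$ with $u(A)>0$.
\end{proof}

\subsection{The class of the extension}
Let $\sigma:V_A\to\tilde V$ be a splitting of~\eqref{eq:ext} as a sequence of bundles on the affine curve $X$. Let $\sigma_s^\flat$ be the flat splitting near $s$ given by the $e_{s,i}$. For $\eta\in\Gamma(X,W^\vee\otimes\Omega^1)$ put
\[
 \kappa(\eta):=\sum_{s\in S}\res_s\langle\eta,\sigma_s^\flat-\sigma\rangle.
\]
By the residue theorem, $\kappa$ does not depend on $\sigma$ and vanishes on $\nabla$-exact forms. Also $\kappa\ne0$. Otherwise, by Serre duality, the $\sigma_s^\flat-\sigma$ would be the expansions of a single section $y\in\Gamma(X,W)$, and $\sigma+y$ would be a flat splitting.

Set $\nabla_t:=\nabla+t\,dz/z$. By a \emph{$t$-cocycle\/} we mean a form $\eta\in\Gamma(X,F^1W^\vee\otimes\Omega^1)$ together with formal meromorphic sections $x_s$ of $F^2W^\vee$ at the points of $S$, such that $\eta-\nabla_tx_s$ belongs to $W^\vee_{>0}\otimes\Omega^1(S)$ for each $s$. Here the valuations are given by~$w_0$.

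\begin{lemma}\label{lm:vanish}
If $t\in N\Z$ and $(\eta,x_s)$ is a $t$-cocycle, then $\kappa(z^t\eta)=0$.
\end{lemma}
\begin{proof}
In this proof we use the valuations given by $w_0+\lambda_t$. The form $\eta_s:=z^t\eta-\nabla(z^tx_s)$ lies in $F^1W^\vee_{>0}\otimes\Omega^1(S)$ for these valuations.

Take $G^\bullet$ from Lemma~\ref{lm:lift}. By strictness we may choose $\sigma$ compatible with $G^\bullet$. We may also choose a local splitting $\sigma_s$ at $s$ that is compatible with $G^\bullet$ and does not decrease valuations: lift an orthogonal basis of $V_A$ adapted to the filtration. Since $m_A\ge m_B$, we have $\sigma_s-\sigma\in F^0W$ and $\nabla\sigma\in F^{-1}W\otimes\Omega^1$. Hence $y_s:=\sigma_s^\flat-\sigma$ satisfies
\[
 y_s\in W_{\ge0}+F^0W,\qquad\nabla y_s\in F^{-1}W\otimes\Omega^1.
\]
Recall that $F^qW^\vee$ annihilates $F^{1-q}W$. Therefore
\[
 \res_s\langle z^t\eta,y_s\rangle=\res_s\langle\eta_s,y_s\rangle-\res_s\langle z^tx_s,\nabla y_s\rangle=0.\qedhere
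\]
\end{proof}

\begin{lemma}\label{lm:half}
We have $h^q(W)=0$ for $q<0$.
\end{lemma}
\begin{proof}
Assume the contrary. Then $\mathbb H^1(F^2\DR(W^\vee))\ne0$. This space embeds into $H^1(X,W^\vee)$, because $W$ has no integer weights.

We first put a non-zero class into a polynomial family of $t$-cocycles. Choose a finite-dimensional space $L$ of collections $(x_s)$ that surjects onto $H^1(\P^1,F^2W^\vee_{\ge0})$. Every class is represented by a $0$-cocycle with $(x_s)\in L$. An element of $L$ extends to a $t$-cocycle exactly when it is killed by
\[
 \nabla_t:L\to H^1\bigl(\P^1,F^1W^\vee_{>0}\otimes\Omega^1(S)\bigr),
\]
and then $\eta$ is unique up to a global section of the same bundle. This map is surjective at $t=0$, since $\mathbb H^2(F^2\DR(W^\vee))=0$. So the $t$-cocycles with $(x_s)\in L$ are the solutions of a finite linear system that depends polynomially on $t$ and has maximal rank at $t=0$. Hence there is a family of $t$-cocycles
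\[
 \eta(t)=\sum_at^ay_a\frac{dz}z,\qquad y_a\in\Gamma(X,W^\vee),
\]
such that $\eta(0)$ is not exact.

Put $D:=\nabla_{z\,d/dz}$ and $y:=\sum_a(-D)^ay_a$. The form $y\,dz/z$ is cohomologous to $\eta(0)$, so $y\ne0$. The forms $z^t(t+D)y'\,dz/z$ are exact for all sections $y'$. Thus Lemma~\ref{lm:vanish} shows that $y$ belongs to
\[
 \cN:=\bigl\{y'\in\Gamma(X,W^\vee):\kappa(z^ty'\,dz/z)=0\text{ for all }t\in N\Z\bigr\}.
\]
This space is stable under $z^{\pm N}$ and $D$.

The generic fiber of $W^\vee$ is irreducible as a differential module over $\C(z^N)$. Indeed, its pullback to $\C(z)$ is the sum of the modules $\zeta^*W^\vee$ with $\zeta^N=1$. They are irreducible and permuted transitively. They are pairwise non-isomorphic, as one sees from the local monodromy at a third point of $S$. Hence $\cN$ spans the generic fiber over $\C(z^N)$.

In particular, there is a non-zero $g\in\C[z^N]$ such that $gz^ay\in\cN$ for $0\le a<N$. So the sections $y'$ with $\kappa(z^ty'\,dz/z)=0$ for \emph{all\/} $t\in\Z$ form a non-zero submodule of $\Gamma(X,W^\vee)$ over $\C[z^{\pm1}]\langle D\rangle$. The latter module is simple: $W^\vee$ is irreducible and has no local eigenvalue $1$, so its direct image is its minimal extension. We conclude that $\kappa=0$, which is a contradiction.
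\end{proof}

\subsection{End of proof of Proposition~\ref{pr:wall}}
The last three lemmas did not use the sign of $m$. So they remain true with $A$ and $B$ interchanged and with $p'$ in place of $p$. Then $W$ is replaced by $W^\vee$ with its Hodge degrees lowered by $m$. We get $h^q(W^\vee)=0$ for $q<m$, that is, $h^q(W)=0$ for $q>1-m$. Since $\sum_qh^q(W)=(k-2)\rk W>0$, this and Lemma~\ref{lm:half} force $m=1$ and prove~(c).\qed

\section{Proof of Theorem~\ref{th:minimal}}\label{sect:proofminimal}
On a chamber with gradient $p$ consider the affine function
\begin{equation}\label{eq:defect}
 4n\cE(w)+C_p(w).
\end{equation}
By~\eqref{eq:DeltaEnd} it equals $\Delta(\End^0V)$ for almost every $V$ above the chamber. It is therefore a constant non-negative integer, which we call the \emph{defect\/} of the chamber. We have to show that all defects vanish. We first do this for an alcove containing a zero of $\cE$, and then find a zero in each alcove.

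Fix a pair $(\rho^*,\alpha^*)$ with $\cE(\rho^*,\alpha^*;\cdot)=\cE$, and let $V^*$ be the corresponding bundle.

\subsection{Alcoves containing a zero}
In the situation of Proposition~\ref{pr:wall}, the cohomology of $W$ has Hodge degree $0$ for the normalization $p$, and Hodge degree $1$ for the normalization $p'$. In both cases $\Delta(W)=0$. So~\eqref{eq:Delta} gives
\begin{equation}\label{eq:cross}
 C_p^{A,B}(w_0)=C_{p'}^{A,B}(w_0)=-2\eps(W)\le0.
\end{equation}
The terms $C^{A,A}$ and $C^{B,B}$ are the same for $p$ and $p'$, and $C^{B,A}=C^{A,B}$. Thus $C_p(w_0)=C_{p'}(w_0)$. It follows that \emph{all chambers of an alcove have the same defect}.

\begin{lemma}\label{lm:zero}
If $\cE$ vanishes at a point $w$ of an alcove, then the defect of this alcove is zero, and $\cE$ vanishes on its intersection with $\cU$.
\end{lemma}
\begin{proof}
The bundle $V^*$ is semistable at $w$. The weights of its Jordan--H\"older factors $U_a$ divide the indices into selections $a$, which we call \emph{blocks}. The gradient of a chamber adjacent to $w$ is the type of a filtration by subbundles of degree zero. So it takes a constant value $p_a$ on each block $a$.

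For $a\ne b$ the stable bundles $U_a$ and $U_b$ have different weights, so there are no non-zero morphisms between them. By~\eqref{eq:RR},
\[
 h_{ab}:=\sum_s\ \sum_{i\in a_s,\,j\in b_s}\{w_{s,j}-w_{s,i}\}-\rk U_a\rk U_b=-\chi\bigl(\Hom(U_a,U_b)_{\ge0}\bigr)\ge0.
\]
With $d:=p_b-p_a$ we obtain
\begin{equation}\label{eq:blocks}
 C_p^{a,b}(w)=d(d-1)h_{ab}+d(d+1)h_{ba}\ge0.
\end{equation}

The gradients of the chambers adjacent to $w$ are the vertices of a convex polytope, the subdifferential of $\cE$ at $w$. It contains $0$, because $\cE\ge0$. Its edges correspond to the faces of codimension one through $w$. Fix a vertex $p$. Modulo constants, $p$ is a linear combination of the edges issuing from $p$.

Let $p_a\ne p_b$. Then for one of these edges the selections $A$ and $B$ of Proposition~\ref{pr:wall} separate $a$ from $b$. They are unions of blocks by part~(b) of that proposition. Letting $w_0$ tend to $w$ in~\eqref{eq:cross} and using~\eqref{eq:blocks}, we get $C_p^{a,b}(w)=0$. If $p_a=p_b$, this is obvious. Hence $C_p(w)=0$, and~\eqref{eq:defect} vanishes.

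Now let $w$ be any point of the alcove, lying in the closure of a chamber with gradient $p$. For an integer $d\ge0$ and $u\notin\Z$ we have
\[
 c(-d,u)=(1-2/k)d^2+d(2\{u\}-1)\ge2d(\{u\}-1/k).
\]
Therefore $C_p(w)\ge4\sum_qg_{I_q}(w)$, where $I_q$ is the selection defined by $p_{s,i}\ge q$. If $w\in\cU$, this gives $4n\cE(w)=-C_p(w)\le0$.
\end{proof}

\subsection{Existence of zeros}
Put $h(w):=\max_{U\subset V^*}\deg_wU$. This function is continuous, and it has the same zeros as $\cE$. The next lemma is a function field analogue of the existence of stable lattices in diagonal orbits~\cite{SW,Solan}.

\begin{lemma}\label{lm:descent}
For any $w\in\ft_\R$ and $s\in S$ there is $w'\in\ft_\R$, differing from $w$ only at~$s$, such that $h(w')=0$ and $\|w'-w\|_\infty\le2h(w)$.
\end{lemma}
\begin{proof}
Among the vectors differing from $w$ only at $s$, let $w'$ minimize $h(w')+\frac12\|w'-w\|_\infty$. The inequality is then clear. Assume that $h(w')>0$. By~\eqref{eq:super}, among the subbundles of degree $h(w')$ there is a smallest one $U_-\ne0$ and a largest one $U_+\ne V^*$.

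Choose an alcove whose closure contains $w'$, and indices $i\in I(U_-)_s$, $j\notin I(U_+)_s$. Decrease $w'_{s,i}$ and increase $w'_{s,j}$ by a small $\delta>0$. By concavity, the degree of every subbundle between $U_-$ and $U_+$ drops by at least $\delta$. So does $h$, which contradicts the choice of $w'$.
\end{proof}

\begin{lemma}\label{lm:adjacent}
Assume that $\cE(w)=0$ and that $w$ is regular at all points of $S$ except possibly $s$. Then $\cE$ has a zero in every alcove whose closure contains $w$.
\end{lemma}
\begin{proof}
Move $w$ slightly into the alcove, and apply Lemma~\ref{lm:descent} at a point $s'\ne s$. The change at $s'$ is small, so we stay in the alcove.
\end{proof}

\subsection{End of proof of Theorem~\ref{th:minimal}}
For $w$ regular at $s$ put $D_{s,i}:=\sum_{j\ne i}(\{w_{s,j}-w_{s,i}\}-\frac12)$. The summands are antisymmetric in $i$ and $j$. So for a subset $J\subset\{1,\ldots,n\}$ with $b$ elements we have
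\begin{equation}\label{eq:D}
 \sum_{i\in J,\,j\notin J}\{w_{s,j}-w_{s,i}\}=\frac{b(n-b)}2+\sum_{i\in J}D_{s,i},\qquad\sum_{i=1}^nD_{s,i}=0.
\end{equation}
If the $w_{s,i}$ are equally spaced modulo $\Z$, then all $D_{s,i}$ vanish. Since $k\ge3$, a regular vector that is equally spaced at $k-1$ points of $S$ lies in $\cU$.

By Lemmas~\ref{lm:descent} and~\ref{lm:adjacent}, some alcove contains a zero of $\cE$. Consider a neighboring alcove, separated from it by a hyperplane $w_{s,i}-w_{s,j}=\mathrm{const}$. Their common face contains a vector that is equally spaced at all $s'\ne s$. By Lemma~\ref{lm:zero} and continuity, $\cE$ vanishes at this vector. By Lemma~\ref{lm:adjacent} the neighboring alcove contains a zero as well.

Thus every alcove contains a zero. Lemma~\ref{lm:zero} now gives part~(a) of the theorem. Together with Propositions~\ref{pr:generic}(d) and~\ref{pr:VHS}(c), it also gives part~(b).\qed

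\section{Proof of Theorem~\ref{th:main}}\label{sect:proofmain}
The Zariski closure of a set of torsion points of a torus is a finite union of torsion cosets~\cite{Laurent}. So it is enough to show that $\Xi$ is not Zariski dense. If it were dense, it would contain a generic sequence. We keep the notation of Section~\ref{sect:limit} for this sequence and derive a contradiction.

Call $w$ \emph{balanced at $s$} if it is regular at $s$ and $|D_{s,i}|<n/12$ for all $i$. In this case the first sum in~\eqref{eq:D} exceeds $b(n-b)/3$ for $0<b<n$. Hence a regular vector that is balanced at three points lies in $\cU$.

\subsection{Four or more singular points}
The following property was found by Deroin and Tholozan~\cite{DT} in rank two. The independence of the complex structure used in its proof is due to Wu~\cite{Wu}; we include the argument.

\begin{lemma}\label{lm:elliptic}
Let $\rho$ be the monodromy of a minimal CPVHS whose exponents lie on no rational hyperplane of $\ft_\R$. If $\gamma$ is a simple closed curve, then all eigenvalues of $\rho(\gamma)$ have absolute value one.
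\end{lemma}
\begin{proof}
Consider the set of points of the Teichm\"uller space at which $\rho$ underlies a minimal CPVHS. It is closed by Proposition~\ref{pr:VHS}(d) and~\eqref{eq:DeltaEnd}. Indeed, for such exponents the ranks and the degrees of the $F^q$ determine the type, and the degrees take values in a discrete set.

Let us check that the set is open. When the complex structure varies, we get a family of filtered bundles with connection. The deformations of $F^\bullet$ as a transversal filtration of the same type are controlled by the complex $\DR(\End^0V)/F^0$, with obstructions in its $\mathbb H^1$. This space has dimension $\sum_{q<0}h^q(\End^0V)=0$. So $F^\bullet$ extends to nearby complex structures.

The flat hermitian form still polarizes the new filtration. On a compact part of $X$ this follows by continuity. Near $s$, write the filtration in a flat eigenbasis of the local monodromy. By Section~\ref{sect:filtered} each $F^q$ has a unique dominant Pl\"ucker coordinate, so the filtration tends to the coordinate flag given by its type, uniformly in the deformation. The hermitian form is diagonal in this basis, so it is non-degenerate on this flag. Being a limit of polarized flags, the flag is polarized, and so are all flags close to it.

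Thus $\rho$ underlies a CPVHS for every complex structure. We can make the hyperbolic length of $\gamma$ arbitrarily small, and Proposition~\ref{pr:VHS}(a) finishes the proof.
\end{proof}

Let $k\ge4$. For $2\le s\le k$ the loop $\gamma_1\gamma_s$ is freely homotopic to a simple closed curve. Let $u_{s,1},\ldots,u_{s,n}$ be the eigenvalues of $\rho(\gamma_1\gamma_s)$. At the points $x_m$ they are algebraic integers. By Theorem~\ref{th:minimal}(a) and Lemma~\ref{lm:elliptic}, their heights tend to zero.

Passing to a subsequence, we may assume that the points $(\xi,u)$ attached to $x_m$ are generic in an irreducible subvariety of $T\times(\C^\times)^{(k-1)n}$. A subvariety of a torus with a generic sequence of points of height tending to zero is a torsion coset~\cite{Zhang}. Moreover, the Galois orbits of these points, over any number field of definition, equidistribute in its maximal compact part $H$~\cite{Bilu,Yuan}. Hence every point of $H$ comes from a point of $\supp\nu$. Note that $H$ maps onto the compact torus $\ft_\R/\Lambda$.

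Let $H'\subset H$ be the open subset where the exponents are balanced at $2,\ldots,k$; we impose no condition at the first point. Unitarity is a closed condition. So, by Theorem~\ref{th:minimal}(b), all points of $H'$ come from unitary representations.

Consider the subset $H_1\subset H$ where $\xi_{1,1}=\ldots=\xi_{1,n}=1$. Each of its components maps onto the corresponding subtorus of $\ft_\R/\Lambda$, and so meets $H'$. On $H_1\cap H'$ we have $\rho(\gamma_1)=1$, so $(u_{s,i})_i$ is a permutation of $(\xi_{s,i})_i$. Therefore one permutation works on a whole component. It is the same for all components, since they are cosets of one subtorus, on which the $\xi_{s,i}$ are distinct characters. After renumbering, $u_{s,i}/\xi_{s,i}=1$ on $H_1$. Hence on $H$ this ratio is a monomial in $\xi_{1,1},\ldots,\xi_{1,n}$.

Now take a point of $H'$ with $(\xi_{1,i})_i=(\zeta,1,\ldots,1)$, where $\zeta\ne1$. Then $u_{s,i}=\zeta^{m_{s,i}}\xi_{s,i}$ for fixed integers $m_{s,i}$, and $\rho(\gamma_1)=1+(\zeta-1)vv^*$ for a unit vector $v$. Fix $s\ge2$, and let $v_i$ be the coordinates of $v$ in an orthonormal eigenbasis of $\rho(\gamma_s)$. Evaluating the characteristic polynomial of $\rho(\gamma_1\gamma_s)$ at $\xi_{s,i}$, we get
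\begin{equation}\label{eq:charpoly}
 \prod_l(\xi_{s,i}-\zeta^{m_{s,l}}\xi_{s,l})=(1-\zeta)\,|v_i|^2\,\xi_{s,i}\prod_{l\ne i}(\xi_{s,i}-\xi_{s,l}).
\end{equation}
Divide by $1-\zeta$ and let our point tend to a point of $H_1\cap H'$. We find that $|v_i|^2\to m_{s,i}$. Thus the integers $m_{s,1},\ldots,m_{s,n}$ are non-negative with sum one, and all but one of them vanish.

Returning to~\eqref{eq:charpoly}, we see that $v_i=0$ whenever $m_{s,i}=0$. So $v$ is an eigenvector of every $\rho(\gamma_s)$. This gives a relation $\zeta\prod_{s\ge2}\xi_{s,i_s}=1$. Since $n\ge2$, we can choose our point of $H'$ so that no such relation holds. This is the required contradiction.

\subsection{Three singular points}
Let $k=3$. We adapt the norm argument used by Blichfeldt for finite linear groups. Let $P_i$ and $P'_j$ be the rank one eigenprojectors of $\rho(\gamma_1)$ and $\rho(\gamma_2)$. For a unitary representation $\tr(P_iP'_j)\in[0,1]$, and if all these numbers are $0$ or $1$, then the representation is reducible. By Theorem~\ref{th:minimal} there are irreducible unitary points in $Z$. So we can choose $i$ and $j$ such that $\phi:=\tr(P_iP'_j)$ is neither identically $0$ nor identically $1$ on $Z$. Put
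\[
 a:=\prod_{l\ne i}(\xi_{1,i}-\xi_{1,l})\prod_{l\ne j}(\xi_{2,j}-\xi_{2,l}),\qquad f:=a^2\phi(1-\phi).
\]
The function $a\phi$ is the trace of $\prod_{l\ne i}(\rho(\gamma_1)-\xi_{1,l})\prod_{l\ne j}(\rho(\gamma_2)-\xi_{2,l})$. Therefore~\eqref{eq:norm} applies to $f$. The curve $X$ has no moduli, so Proposition~\ref{pr:VHS}(a) gives $\log|f|\le Cn^3$ on $\cK$, with an absolute constant $C$. Above $\cU$ we have $|f|\le|a|^2/4$ almost everywhere.

Let $\delta$ be the Haar measure of the complement of $\cU$ in $\ft_\R/\Lambda$. Each $D_{s,i}$ is distributed as a sum of $n-1$ independent variables uniform on $[-\frac12,\frac12]$. By Hoeffding's inequality, $|D_{s,i}|\ge n/12$ with probability at most $2e^{-n/72}$. Hence $\delta\le6ne^{-n/72}$.

The function $\log|1-\E(x)|$ has mean zero and $L^2$-norm less than one. So $\log|a|$ has mean zero and $L^2$-norm at most $2n$, and its integral over $\cU/\Lambda$ is at most $2n\sqrt\delta$. Now~\eqref{eq:norm} yields
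\[
 0\le-(1-\delta)\log4+4n\sqrt\delta+Cn^3\delta.
\]
This is false for all sufficiently large $n$, and Theorem~\ref{th:main} follows.\qed

\end{document}
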